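# UNIQUENESS THRESHOLDS FOR COLORINGS ON LATTICES VERSUS TREES

Claude

*Autonomous unpublished manuscript*

Proper $q$-colorings of the $\Delta$-regular tree have a unique Gibbs measure exactly when $q\ge\Delta+1$. We prove that this many colors give uniqueness on every graph of maximum degree $\Delta$ and subexponential growth. We then show that $\mathbb Z^d$ does strictly better than the tree of the same degree: for every $d\ge2$ it has uniqueness already at $q=2d$. We also prove a conjecture of Borgs, Chayes, Kahn and Lovász on counting colorings of arbitrary graphs with $q\ge\Delta+1$ colors.

## 1. Definitions.

DEFINITION 1. Let $\Lambda$ be a finite set of vertices in a graph $G$, and let $\tau$ assign colors from $\{1,\dots,q\}$ to its outer boundary $\partial\Lambda$. We write $\mu_\Lambda^\tau$ for the uniform distribution on colorings of $\Lambda$ in which no edge meeting $\Lambda$ is monochromatic. A *Gibbs measure* is a distribution on proper colorings of $G$ with these conditional laws, and $G$ has *uniqueness* if there is exactly one.

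Write $d_A$ for the total variation distance between marginals on $A$. Uniqueness follows if, for each finite $A$, a suitable choice of $\Lambda$ makes $\sup_{\tau,\tau'}d_A(\mu^\tau_\Lambda,\mu_\Lambda^{\tau'})$ arbitrarily small.

DEFINITION 2. A graph has *subexponential growth* if the ball of radius $r$ about each vertex has $e^{o(r)}$ vertices. A sequence of finite graphs of bounded degree, with sizes tending to infinity, *converges locally* if for every $r$ the ball of radius $r$ about a uniformly chosen vertex converges in law.

**2. Background.** On the $\Delta$-regular tree, uniqueness fails for $q\le\Delta$ [6] and holds for $q\ge\Delta+1$ [11]. Sokal [18] suggested that $q\ge\Delta+1$ might suffice on all graphs of maximum degree $\Delta$. Sly [17] showed that the tree is not the worst case for general spin systems, and left the question for colorings open.

Lattices are the classical test case. Dobrushin's condition gives uniqueness for $q>2\Delta$ [16]. Goldberg, Martin and Paterson [10] reached about $3.53d$ colors on $\mathbb Z^d$ and ten on $\mathbb Z^3$, and six colors suffice on $\mathbb Z^2$ [1]. Four and five colors on $\mathbb Z^2$ are part of [18, Problem 3.2]; see [15] for recent sampling algorithms. Uniqueness fails when $d$ is large compared with $q$ [14], and the general case is [3, Question 5.2].

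Two recent papers on the Glauber dynamics come closest to our results. Boban et al. [4] prove optimal mixing, with boundary conditions, for $q\ge(1+\delta)\Delta$ and large $\Delta$. By standard arguments [9] this gives uniqueness on $\mathbb Z^d$ for $q\ge(2+\delta)d$ in high dimensions. Mizgerd [12] proves rapid mixing for all $q\ge\Delta+2$ by means of an inequality for three-colorings.

Mizgerd's inequality is our starting point. Lemmas 1–3 below are his, in a slightly extended form, and for $q\ge\Delta+2$ Theorem 1 needs only standard tools in addition. Our main contribution is Theorem 2, at a value of $q$ where his bound on the spectral gap is zero.

**3. Our approach.** We write a function of the coloring as the divergence of a flow along swaps of two-colored trees. Mizgerd's inequality bounds the energy of this flow, with weight $q-\deg v$ at each vertex $v$. For $q\ge\Delta+1$ this bounds the variance of sums of one-vertex functions, and revealing vertices at random turns that bound into decay of correlations.

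On $\mathbb Z^d$ with $q=2d$ all these weights vanish. The tree has no uniqueness there, so a proof must use cycles. We show that two adjacent unit squares, suitably colored, make the inequality strict. Three further steps exploit this gain.

- We choose a flow whose value on a tree does not depend on whether such squares are attached to it.
- We attach the squares by local recoloring, in the spirit of the enhancements of Aizenman and Grimmett [2].
- We reveal vertices in an order that always leaves room for this recoloring.

**4. Main results.** Throughout, $\Delta\ge2$.

THEOREM 1. *Let $q\ge\Delta+1$. There are $C,c>0$, depending only on $q$ and $\Delta$, such that on every graph of maximum degree at most $\Delta$, for all finite $A\subset\Lambda$ and all $\tau,\tau'$,*
$$d_A(\mu_\Lambda^\tau,\mu_\Lambda^{\tau'})\le C|A|\sum_{w\in\partial\Lambda:\ \tau_w\ne\tau'_w}e^{-c\,\mathrm{dist}(A,w)}.$$
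*In particular, every such graph of subexponential growth has uniqueness.*

THEOREM 2. *Let $d\ge2$ and $q\ge2d$. Then $\mathbb Z^d$ has uniqueness. Moreover, there is $c>0$ such that for all large $n$, with $\Lambda=[-n,n]^d$ and $A=[-n/2,n/2]^d$,*
$$\sup_{\tau,\tau'}d_A(\mu_\Lambda^\tau,\mu_\Lambda^{\tau'})\le e^{-cn}.$$

The last result needs no growth assumption. Borgs, Chayes, Kahn and Lovász [5] proved it for $q>2\Delta$ and expected $q\ge\Delta+1$ to suffice. Let $Z(G)$ be the number of proper $q$-colorings of $G$.

THEOREM 3. *If $q\ge\Delta+1$ and the graphs $G_n$ have maximum degree at most $\Delta$ and converge locally, then $|V(G_n)|^{-1}\log Z(G_n)$ converges.*

**5. Proofs.** We set up flows, prove six lemmas, and deduce Theorem 1.

Consider a finite loopless multigraph with some *marked* vertices. Two parallel edges count as a cycle. For a proper coloring $\sigma$ and a pair of colors $\alpha$, an *$\alpha$-chain* is a component of the subgraph induced by the vertices with colors in $\alpha$. It is *movable* if it is a tree with no marked vertex. Let $\sigma^T$ be obtained by exchanging the two colors on $T$. Put
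$$\nabla_{\alpha,T}f(\sigma)=\tfrac12\bigl(f(\sigma)-f(\sigma^T)\bigr)$$
if $T$ is a movable $\alpha$-chain of $\sigma$, and $0$ otherwise. For fixed $\alpha$ these are commuting orthogonal projections in the norm $\|f\|^2=\sum_\sigma f(\sigma)^2$.

A *flow* is built from the following data:

- an ordered independent set $Y$ of unmarked vertices, each of mass $0$;
- positive masses $m_v$ on the other unmarked vertices, with distinct subset sums;
- a function $h$ that does not depend on $\sigma_Y$;
- for each $y\in Y$, a function $f_y$ that does not depend on the colors of earlier vertices of $Y$.

With $m(T)=\sum_{v\in T}m_v$, its values are $J_{\alpha,\{y\}}=\nabla_{\alpha,\{y\}}f_y$ for $y\in Y$, and for $T\not\subset Y$,
$$J_{\alpha,T}=\frac{D_{\alpha,T}h}{m(T)},\qquad D_{\alpha,T}=\nabla_{\alpha,T}\prod_{m(T')<m(T)}(1-\nabla_{\alpha,T'}).$$
Put $g_\alpha=\sum_TJ_{\alpha,T}$. The *divergence* is $g=\sum_\alpha g_\alpha$. We write $\mathcal Lh$ for the part of $g$ coming from $T\not\subset Y$.

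Swaps of $\alpha$-chains divide the colorings into Boolean cubes, whose characters are indexed by sets of chains. The projection $D_{\alpha,T}$ keeps the characters whose lightest movable chain is $T$. We record three facts.

(F1) Every flow is a limit of flows with $Y=\varnothing$. Indeed, give the $i$th vertex of $Y$ mass $\delta^{|Y|+1-i}$, replace $h$ by $h+\sum m_yf_y$, and let $\delta\to0$.

(F2) Let $E_y$ average over the $k_y$ colors available at $y$, and put $E_Y=\prod_yE_y$. Then $r_y:=\sum_\alpha J_{\alpha,\{y\}}=\frac12k_y(1-E_y)f_y$. For any order on $Y$, every $r$ with $E_Yr=0$ occurs as $\sum_yr_y$: take $r_y=(1-E_y)\prod_{y'<y}E_{y'}r$ and $f_y=2r_y/k_y$.

(F3) For any $Y$ and any masses, every $g$ orthogonal to the functions invariant under movable swaps is a divergence. Indeed, on functions not depending on $\sigma_Y$, the operator $E_Y\mathcal L$ is symmetric and its kernel consists of the invariant functions. Solve $E_Y\mathcal Lh=E_Yg$ and apply (F2) to $g-\mathcal Lh$.

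For a flow on the three-colorings of $H$, define
$$b_v=\frac{3-\deg_Hv}2,\qquad b(T)=\sum_{v\in T}b_v,\qquad Q_H=\|g\|^2-\sum_{\alpha,T}b(T)\|J_{\alpha,T}\|^2.$$
By (F2), for $y\in Y$,
$$b_y\sum_\alpha\|J_{\alpha,\{y\}}\|^2=\min(1,b_y)\|r_y\|^2.\tag{1}$$

Suppose the first vertex $y$ of $Y$ has degree at most two, and let $H_0=H-y$. The *successors* of $H$ are three copies of $H_0$ if $\deg y=0$, and two copies if $\deg y=1$. If $y$ has edges to $z$ and $z'$, they are $H_0$ and the graph $H_1$ obtained from $H_0$ by identifying $z$ with $z'$ and adding their masses. The identified vertex is marked if $z$ or $z'$ is marked, or if $z=z'$. We omit $H_1$ if $z$ and $z'$ are adjacent. Restricting $h$ and the remaining $f_{y'}$ gives a flow on each successor.

LEMMA 1. *$Q_H$ is at least the sum of $Q$ over the successors of $H$.*

PROOF. If $\deg y\le1$, then $g=g^0+r_y$ is an orthogonal sum, where $g^0$ is the divergence on $H_0$. When $\deg y=1$, the weight $b$ of a chain containing the neighbor of $y$ changes by $+\frac12$ in one extension to $y$ and by $-\frac12$ in the other. By (1) we have equality.

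Let $\deg y=2$. For each $\alpha$, match the colorings of $H$ with those of its successors as follows.

- If $z,y,z'$ all have colors in $\alpha$, go to $H_1$.
- If $z,z'$ both have the third color, go to $H_0$ or $H_1$ according as $y$ has the smaller or larger color of $\alpha$.
- Otherwise go to $H_0$.

This bijection preserves the values $J_{\alpha,T}$ for $T\ne\{y\}$. It preserves $b(T)$ except when $z$ and $z'$ both have colors in $\alpha$. In that case $b_H(T)=b_{H_1}(T)+1$ if $y\in T$. If instead $y$ has the third color, then $b_H(T)=b_{H_0}(T)-\omega(T)$, where $2\omega(T)$ counts the edges from $y$ to $T$.

A coloring of $H_0$ with $\sigma_z\ne\sigma_{z'}$ has one extension, and there $g=g^0$. Suppose $\sigma_z=\sigma_{z'}=1$, say, and put $\delta_\alpha=g^0_\alpha-g^1_\alpha$, so that $\delta_{23}=0$. The two extensions have $g=u+\rho$ and $g=u'-\rho$, where $u=g^0-\delta_{12}$, $u'=g^0-\delta_{13}$ and $r_y=\pm\rho$. They contribute
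$$(u+\rho)^2+(u'-\rho)^2-\rho^2\ge2uu'=(g^0)^2+(g^1)^2-\delta_{12}^2-\delta_{13}^2$$
to $\|g\|^2-\frac12\|r_y\|^2$. It therefore suffices to prove, on each $\alpha$-cube of $H_0$ in which $z,z'$ have colors in $\alpha$, that
$$\sum_{\sigma:\,\sigma_z=\sigma_{z'}}\bigl(\delta_\alpha^2+J_*^2\bigr)\le\sum_\sigma\sum_T\omega(T)(J^0_{\alpha,T})^2.\tag{2}$$
Here $J_*$ is the value of the flow on the chain of $H_1$ containing the identified vertex.

By orthogonality we may fix a character of the chains not containing $z,z'$. Let $M$ be the least mass of a movable chain in it, or $\infty$ if there is none. Regard immovable chains as having infinite mass.

Suppose $z,z'$ lie in different chains, with masses $s,s'$ and signs $\xi,\xi'$, where $\xi=\xi'$ means $\sigma_z=\sigma_{z'}$. Write the corresponding part of $h$ as $p_0+p\xi+p'\xi'+p''\xi\xi'$. Let $j,j',j''$ be $p/s$, $p'/s'$, $p''/\min(s,s')$, each replaced by $0$ unless its denominator is less than $M$. On $\{\xi=\xi'\}$ write $\delta_\alpha=\delta_0+\delta_1\xi$ and $J_*=j_*\xi$. Then (2) reads
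$$\delta_0^2+\delta_1^2+j_*^2\le j^2+j'^2+j''^2.$$
We have $|\delta_0|\le|j''|$. If $s+s'<M$ and $\theta=s/(s+s')$, then $j_*=\theta j+(1-\theta)j'$ and $\delta_1=(1-\theta)j+\theta j'$, and convexity gives the claim. Otherwise $j_*=0$ and $\delta_1=(1-s/M)j+(1-s'/M)j'$, omitting any term whose mass is not less than $M$. The remaining weights sum to at most one, so the claim holds again.

Finally, suppose $z,z'$ lie in one chain. If their colors differ, the left side of (2) is empty. Otherwise this chain is immovable in $H_1$, so $J_*=0$, $|\delta_\alpha|\le|j|$ and $\omega=1$. □

LEMMA 2. *$Q_H\ge0$ for every flow.*

PROOF. By (F1) assume $Y=\varnothing$, and use induction on the number of vertices. We may assume that some unmarked vertex has $b_v>0$. Let $m'=m-tb$, where $t>0$ is the first time a mass vanishes. After perturbing $m$, only one mass vanishes, at a vertex $y$, and the other masses have distinct subset sums. By (F3) there is a flow $J'$ with $Y=\{y\}$, masses $m'$, a function $h'$, and the same divergence $g$.

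For each normalized character containing a movable chain, let $T,T'$ be its lightest movable chains for $m,m'$. Let $j,j'$ be its coefficients in $g_\alpha,g'_\alpha$. Its coefficients in $h,h'$ are $m(T)j$ and $m'(T')j'$. Summing over all pairs, cubes and characters, Parseval's identity gives
$$\sum m(T)j(j'-j)=\sum m'(T')j'(j'-j)=0.$$
Hence
$$\sum\bigl(m(T)-m'(T')\bigr)(j'^2-j^2)=\sum\bigl(m(T)+m'(T')\bigr)(j'-j)^2\ge0.$$
Since $tb(T)\le m(T)-m'(T')\le tb(T')$, we get $Q_H(J)\ge Q_H(J')$. As $\deg y\le2$, Lemma 1 and induction finish the proof. □

We return to $q\ge3$ colors. A *system* is a finite graph whose marked vertices are *pinned* to given colors, with edges between pinned vertices discarded. The other vertices are *free*. The symbols $\mu$ and $\mathbb E$ refer to a uniform proper coloring.

Choose a triple $\Gamma$ of colors, the set of vertices with colors in $\Gamma$, and all other colors. A flow restricts to the three-colorings of the induced graph $H$; we extend its functions by zero to colorings with other values at the pinned vertices. Let $\mathcal Q\ge0$ be the sum of $Q_H$ over all these choices.

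LEMMA 3. *Every flow on a system satisfies*
$$\|g\|^2\ge\mathcal Q+\frac12\sum_{\alpha,T}\sum_{v\in T}(q-\deg v)\|J_{\alpha,T}\|^2.$$

PROOF. For fixed $\alpha$ the $J_{\alpha,T}$ are orthogonal. For disjoint $\alpha,\beta$ we have $\langle g_\alpha,g_\beta\rangle\ge0$: when $Y=\varnothing$ these functions are images of $h$ under commuting positive semidefinite operators, and (F1) covers the general case. Therefore
$$\|g\|^2\ge\sum_\Gamma\Bigl\|\sum_{\alpha\subset\Gamma}g_\alpha\Bigr\|^2-(q-3)\sum_{\alpha,T}\|J_{\alpha,T}\|^2.$$
A movable $\alpha$-chain $T$ has $|T|-1$ edges, and each edge leaving it lies in $H$ for exactly one $\Gamma\supset\alpha$. Thus
$$\sum_{\Gamma\supset\alpha}b_H(T)=q-3+\tfrac12\sum_{v\in T}(q-\deg v).$$
Now substitute the definition of $Q_H$. □

The next lemma is the usual degeneracy argument for Kempe changes; see [13].

LEMMA 4. *Suppose all free vertices have degree at most $q$. Suppose also that every component of free vertices contains a vertex of degree less than $q$, or one with two pinned neighbors of the same color. Then movable swaps connect all colorings.*

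PROOF. In the second case we may delete one of the two edges. So choose a free vertex $o$ of degree less than $q$. The system without $o$ satisfies the hypothesis, and by induction its colorings are connected.

We lift each swap of an $\alpha$-chain $T$. If a color outside $\alpha$ is available at $o$, first move $o$ to that color. Otherwise $o$ has at most one neighbor colored in $\alpha$, so $T$ or $T\cup\{o\}$ is movable. At the end, move $o$ to its target color. □

The next two lemmas are versions of known arguments; see [7, 8] for the first and [9] for the second. Consider a random increasing set $P_t$ of free vertices, independent of $\sigma$, with $P_0=\varnothing$. When $P_t=P$, each vertex of a prescribed set $X(P)$ joins it at rate one.

LEMMA 5. *Suppose that for every attainable $P$ and $\sigma_P$, the conditional law satisfies:*

(a) *every possible color at a vertex of $X(P)$ has probability at least $\varepsilon$;*

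(b) $\operatorname{Var}\bigl(\sum_{x\in X(P)}\phi_x(\sigma_x)\bigr)\le C\sum_x\|\phi_x\|_\infty^2$ *for all functions $\phi_x$.*

*Then $\operatorname{Var}f\le e^{Ct/\varepsilon}\,\mathbb E\operatorname{Var}(f\mid\sigma_{P_t})$ for all $f$.*

PROOF. In a conditional law take $\phi_x=\mathbb E[f\mid\sigma_x]-\mathbb Ef$. Then $\|\phi_x\|_\infty^2\le\varepsilon^{-1}\operatorname{Var}\phi_x$ and $\sum\operatorname{Var}\phi_x=\operatorname{Cov}(f,\sum\phi_x)$. Cauchy–Schwarz gives $\sum\operatorname{Var}\phi_x\le(C/\varepsilon)\operatorname{Var}f$. Hence $V(t)=\mathbb E\operatorname{Var}(f\mid\sigma_{P_t})$ satisfies $V'\ge-(C/\varepsilon)V$. □

LEMMA 6. *Let free vertices have degree at most $\Delta$, and let $B=\{v:\mathrm{dist}(v,A)<r\}$. Suppose a random set $U$ of free vertices, independent of $\sigma$, satisfies for some $K\ge1$:*

(i) $\operatorname{Var}f\le K\,\mathbb E\operatorname{Var}(f\mid\sigma_{U^c})$ *for all $f$;*

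(ii) *each self-avoiding path in $B$ with $\ell$ vertices lies in $U$ with probability at most $K(4\Delta)^{-\ell}$.*

*If $f,f'$ take values in $[0,1]$ and depend only on $\sigma_A$ and $\sigma_{B^c}$, respectively, then $|\operatorname{Cov}(f,f')|\le C|A|e^{-cr}$, where $C,c>0$ depend only on $K$.*

PROOF. Take independent copies $U_1,\dots,U_k$ of $U$. Put $f_0=f$ and $f_i=\mathbb E[f_{i-1}\mid\sigma_{U_i^c}]$. By (i), the average of $f_k$ over the sets is within $(1-1/K)^k$ of $\mathbb Ef$ in $L^2(\mu)$.

Step $i$ averages only over the components of $U_i$ meeting the set on which $f_{i-1}$ depends. Enlarge that set by these components and their neighbors. If it stays in $B$, then $\mathbb E[f_kf']=\mathbb E[ff']$. Otherwise some walk from $A$ with $r$ vertices splits into $k$ consecutive, possibly empty, self-avoiding paths, the $i$th lying in $U_i$. By (ii) this has probability at most
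$$|A|\Delta^r2^{r+k}K^k(4\Delta)^{-r}=|A|(2K)^k2^{-r}.\tag{3}$$
Take $k=\lfloor r/(2\log_2(2K))\rfloor$. □

PROOF OF THEOREM 1. Consider any system with free degrees at most $\Delta<q$. Take $Y=\varnothing$ and masses in $[1,2]$. Lemma 3 gives $\|\mathcal Lh\|^2\ge\frac14\langle h,\mathcal Lh\rangle$, and by Lemma 4 the kernel of $\mathcal L$ consists of the constants. Thus
$$\operatorname{Var}h\le4\sum_{\alpha,T}|T|^{-1}\,\mathbb E(\nabla_{\alpha,T}h)^2.$$
For $h=\sum\phi_v(\sigma_v)$ the right side is at most $4q\sum\|\phi_v\|_\infty^2$. Every possible color at a free vertex has probability at least $q^{-\Delta-1}$, since we can impose it and recolor the free neighbors greedily.

So Lemma 5 applies with $X(P)$ the set of all remaining free vertices. Lemma 6 applies with $U$ the set remaining at time $\log(4\Delta)$.

Now delete, one at a time, the edges $vw$ with $v\in\Lambda$ and $\tau_w\ne\tau'_w$. Restoring such an edge conditions on $\sigma_v\ne\tau_w$, an event of probability at least $\frac12$. By Lemma 6, it changes the marginal on $A$ by at most $C|A|e^{-c\,\mathrm{dist}(A,w)}$. Starting from $\tau'$ leads to the same final system, which proves the bound. Taking $\Lambda$ to be a large ball about $A$ gives uniqueness under subexponential growth. □

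**6. Proof of Theorem 2.** By Theorem 1 we may assume $q=2d$. Constants now depend only on $d$. We consider the box $\Lambda=[-n,n]^d$, for large $n$, with arbitrary boundary colors and with any subset of the edges leaving $\Lambda$ deleted.

*The gain from cycles.* A *domino* consists of six vertices $w,z_0,z_\pm,u_\pm$, with $w$ adjacent to the three $z$'s and $u_\pm$ adjacent to $z_0$ and $z_\pm$.

LEMMA 7. *Consider a flow on the three-colorings of $H$, and a family of vertex-disjoint dominoes whose vertices $u_\pm$ lie in $Y$ and have degree two. Let $N_\alpha(T)$ count those with $w\in T$ whose three $z$'s have the color outside $\alpha$. Then*
$$Q_H\ge\frac18\sum_\sigma\sum_{\alpha,\ T\not\subset Y}N_\alpha(T)J_{\alpha,T}^2.$$

PROOF. Decompose $r=\sum r_y$ orthogonally into the functions $r_S=\prod_{y\in S}(1-E_y)\prod_{y\notin S}E_yr$, for nonempty $S\subset Y$. The sum of (1) over $y$ equals $\sum_S\min(1,b_{\min S})\|r_S\|^2$. This is largest when $Y$ is ordered by increasing degree. By (F2) we may reorder $Y$ in this way, keeping $h$ and $r$, without increasing $Q_H$. Among the vertices of degree two, put the $u_\pm$ first.

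Apply Lemma 1 repeatedly to eliminate the vertices of $Y$ of degree at most one, and then all the $u_\pm$. Degrees of the remaining vertices of $Y$ do not change. We obtain $Q_H\ge\sum Q_{H'}$, summed over the final graphs $H'$.

Call a domino *contracted* in $H'$ if both of its eliminations were identifications. Then $w$ has three parallel edges to one vertex. Deleting one of them changes neither the colorings nor the movable chains, but raises $b_w$ by $\frac12$. Apply Lemma 2 after these deletions. It gives
$$Q_{H'}\ge\tfrac12\sum_{\alpha,\ T\not\subset Y}\#\{\text{contracted dominoes with }w\in T\}\,\|J_{\alpha,T}\|^2.$$

Pull this back to $H$ by the bijections in the proof of Lemma 1. If the $z$'s have the color outside $\alpha$, then $\{u_+\}$ and $\{u_-\}$ are $\alpha$-chains, and exactly one of their four joint colorings leads to contraction. The value $J_{\alpha,T}$ is the same for all four. □

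In $\mathbb Z^d$ we use the dominoes $z_0=w+e$, $z_\pm=w\pm e'$, $u_\pm=w+e\pm e'$, for orthogonal unit vectors $e,e'$. Call such a domino in $\Lambda$ *active* for $\alpha$ if:

- the $z$'s have a common color $k\notin\alpha$;
- the $u_\pm$ lie in $Y$ and have colors in $\alpha$;
- all other neighbors of the $u_\pm$ have colors outside $\alpha\cup\{k\}$.

From now on $N_\alpha(T)$ counts the active dominoes with $w\in T$. Divide all dominoes into boundedly many vertex-disjoint families. Applying Lemma 7 to each family and using Lemma 3, we get, with any further pinning,
$$\mathbb Eg^2\ge c\sum_{\alpha,\ T\not\subset Y}\mathbb E\bigl[N_\alpha(T)J_{\alpha,T}^2\bigr].\tag{4}$$

*The order of revealing.* Put $R=30$. For a unit vector $e$, the *half-cube in front of $x$* is
$$\mathcal C(x,e)=\{v:\|v-x\|_\infty\le R,\ \langle v-x,e\rangle\ge1\}.$$

LEMMA 8. *There is $L>R$ for which the set $W=\{x:x_i\in L\mathbb Z\text{ for some }i\}$ has a rank function with finitely many values and the following properties. Distinct points within $\ell^\infty$-distance $R$ have distinct ranks. Each $x\in W$ has a direction $e(x)$ such that all points of $W\cap\mathcal C(x,e(x))$ have larger rank than $x$.*

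PROOF. Define $R_1=0$, $t(k,r)=R_k+3R(R_k-r+1)$ and $R_{k+1}=t(k,0)$. Take $L=2(R_d+R)$. Let $s_1(x)\le\dots\le s_d(x)$ be the distances of the coordinates of $x$ from $L\mathbb Z$, and put $s_{d+1}=\infty$.

For $k=1,\dots,d$ and $r=R_k,\dots,0$, remove from $W$ all remaining points with $s_k=r$ and $s_{k+1}>t(k,r)$. By induction, just before step $(k,r)$ every remaining point has $s_k\le R_k$, and those with $s_k>r$ have $s_{k+1}\le t(k,r)-3R$. In particular every point is eventually removed.

Let $x$ be removed at step $(k,r)$. Choose a coordinate at distance $r$ from $L\mathbb Z$, and let $e(x)$ increase that distance. For $v\in\mathcal C(x,e(x))$ that distance exceeds $r$. The $k$ smallest distances remain at most $r+R$, while the others exceed $t(k,r)-R\ge r+2R$. Thus $s_k(v)>r$ and $s_{k+1}(v)>t(k,r)-R$, so $v$ is not a remaining point.

Rank the points in reverse order of removal, and break ties by residue class modulo $R+1$. □

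Let $\Lambda'=[-n+L,n-L]^d$ and $W'=W\cap\Lambda'$. A *predecessor* of $x\in W'$ is a point of $W'$ of smaller rank within $\ell^\infty$-distance $R$. Let $X(P)$ consist of the points of $W'\setminus P$ whose predecessors all lie in $P$. This defines the process $P_t$.

Fix an attainable $P$ and pin its colors. Write $X=X(P)$, and call the vertices of $\Lambda\setminus(P\cup X)$ *light*. Distinct points of $X$ are more than $R$ apart. For $v\in W'\setminus P$ the half-cube in front of $v$ is light, since its points in $W'$ have $v$ as a predecessor. The components of $\Lambda\setminus W$ and the shell $\Lambda\setminus\Lambda'$ are also light. Consequently,
$$\text{every light vertex lies in, or is adjacent to, a light cube of side }R.\tag{5}$$
Let $Y$ be the set of light vertices with odd coordinate sum.

*Local recoloring.* Fix $\alpha$. An extension of a proper partial coloring is *safe* if it can be made one vertex at a time so that each vertex receiving a color in $\alpha$ has at most one neighbor already colored in $\alpha$. A safe extension never joins two $\alpha$-chains or closes a cycle in one.

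LEMMA 9. *Let $U$ be a connected uncolored set containing a vertex $o$ with two neighbors of the same color outside $\alpha$. Then there is a safe extension to $U$.*

PROOF. Color $U$ in order of decreasing distance from $o$ within $U$. Each vertex has at most $q-1$ colored neighbors when its turn comes, counting the two given neighbors of $o$ as one. Use a color outside $\alpha$ if possible. Otherwise at most one neighbor is colored in $\alpha$, and a color of $\alpha$ can be used safely. □

Lemma 9 gives a safe extension to any connected uncolored set containing a cube of side $R$. Indeed, we can first give two neighbors of the cube's center a common color outside $\alpha$, which leaves the rest connected. In particular our systems have colorings.

LEMMA 10. *Let $K$ be a translate of $[-5,5]^d$ such that $K^+=K\cup\partial K$ is light. Suppose $z\in\partial K$ has a color in $\alpha$ and the rest of $K^+$ is uncolored. There is a safe extension to $K^+$ in which the chain of $z$ contains the vertex $w\in K$ of an active domino.*

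PROOF. Choose coordinates with $K=[-5,5]^d$ and $z_1=-6$. From $z$ take one step in direction $e_1$, and then move the other coordinates monotonically to zero. Continue along the first axis to whichever of $0,e_1$ lies in $Y$, and call it $w$. This path is induced. Color it alternately with the colors of $\alpha$.

Take the domino at $w$ with $e=e_1$ and $e'=e_2$. Give its $z$'s a third color, its $u_\pm$ a color in $\alpha$, and all other neighbors of the $u_\pm$ a fourth color. This is proper and safe. The vertex $w+2e_1$ has two neighbors of the fourth color. By Lemma 9 it remains to check that the uncolored part of $K^+$ is connected.

In the layers $x_1\ge-4$, each line parallel to $e_1$ meets the colored set in an interval. An uncolored vertex can therefore move along its line to the uncolored layer $x_1=5$, or to the layer $x_1=-4$ off the axis. From the latter it can move away from the axis to a wholly uncolored line.

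An uncolored vertex with $x_1=-5$ has an uncolored neighbor with $x_1=-4$. Finally, each component of the face $x_1=-6$ with $z$ removed contains a corner of that face, and the neighbor of this corner in $K$ is uncolored. □

For $x\in X$ let $K(x)$ be the translate of $[-5,5]^d$ centered at $x+7e(x)$. The sets $K^+(x)$ are light and pairwise disjoint. The vertex $x+e(x)$ lies in $\partial K(x)$, and $x$ is its only neighbor outside $K^+(x)$.

Order $X$ arbitrarily. Let $\mathcal E_{x,\alpha}$ be the event that $x$ lies in a movable $\alpha$-chain $T_\alpha(x)$ and is the largest point of $X$ in it.

LEMMA 11. *If neither color of $\alpha$ appears on a pinned neighbor of $x$, then*
$$\mu\bigl(\mathcal E_{x,\alpha},\ N_\alpha(T_\alpha(x))\ge1\mid\sigma_{X\setminus\{x\}}\bigr)\ge c.$$

PROOF. Start from any coloring. Erase $x$, its light neighbors, and a light cube for each of them as in (5). Give $x$ a color in $\alpha$, and extend safely to each erased component. The chain of $x$ is now movable and contains no other point of $X$.

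Next erase $K^+(x)$, give $x+e(x)$ the other color of $\alpha$, and apply Lemma 10. The stated event now holds. We changed only a fixed bounded set disjoint from $X\setminus\{x\}$, so the map is boundedly many-to-one. □

Swapping $T_\alpha(x)$ shows that both colors of $\alpha$ have probability at least $c/2$. So condition (a) of Lemma 5 holds.

*The variance bound.* For $x\in X$ let $F_x$ be a function of $\sigma_{\ge x}=(\sigma_{x'}:x'\in X,\ x'\ge x)$. Let $j_{x,\alpha}$ equal $\nabla_{\alpha,T_\alpha(x)}F_x$ on $\mathcal E_{x,\alpha}$, and zero elsewhere. Put $\Psi=\sum_{x,\alpha}j_{x,\alpha}$.

LEMMA 12. *For every such family of functions,*
$$\mathbb E\bigl(\mathbb E[\Psi\mid\sigma_X]\bigr)^2\ge c\sum_{x,\alpha}\mathbb E\bigl[N_\alpha(T_\alpha(x))\,j_{x,\alpha}^2\bigr]\ge c'\sum_{x,\alpha}\mathbb Ej_{x,\alpha}^2.$$

PROOF. We first show that movable swaps of light chains connect any two colorings $\sigma,\sigma'$ that agree on $X$. Treat each light component separately. By (5) it contains a cube of side $R$. Choose two well-separated vertices $o,o'$ deep inside this cube.

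Since $q=2d$, two neighbors of $o$ share a color in $\sigma$, and two neighbors of $o'$ share a color in $\sigma'$. Removing either or both pairs leaves the component connected. By Lemma 9 some coloring $\sigma''$ agrees with $\sigma$ on the first pair and with $\sigma'$ on the second. Lemma 4, with one pair pinned at a time, connects $\sigma$ to $\sigma''$ and $\sigma''$ to $\sigma'$.

By (F3), with $X$ temporarily marked, there is therefore a flow on light chains with divergence $\mathbb E[\Psi\mid\sigma_X]-\Psi$. Let its functions be $h_0$ and $(f_y)_{y\in Y}$. Now unmark $X$, give its $i$th point $x_i$ mass $M^i$, and replace $h_0$ by
$$h=h_0+\sum_iM^iF_{x_i}.$$
For large $M$ the flow on light chains is unchanged. If $x_i$ is the largest point of $X$ in $T$, then $D_{\alpha,T}F_{x_k}=0$ for $k>i$, and $D_{\alpha,T}F_{x_i}=\nabla_{\alpha,T}F_{x_i}$. Thus $J_{\alpha,T}\to\nabla_{\alpha,T}F_{x_i}$ as $M\to\infty$, and the divergence tends to $\mathbb E[\Psi\mid\sigma_X]$. The first inequality follows from (4).

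On $\mathcal E_{x,\alpha}$ the value of $j_{x,\alpha}^2$ is determined by $\sigma_{>x}$. So the second inequality follows from Lemma 11. □

LEMMA 13. *For all $x\in X$ and $\alpha$, we have $\mathbb E[\,|T_\alpha(x)\cap X|;\ x\text{ lies in a movable }\alpha\text{-chain}]\le C$.*

PROOF. Make $x$ the largest point of $X$, so that the event is $\mathcal E_{x,\alpha}$. Let $F_x$ indicate one color of $\alpha$ at $x$, and let the other functions be zero. Then $|\Psi|\le q$, and Lemma 12 gives
$$\mathbb E[N_\alpha(T_\alpha(x));\ \mathcal E_{x,\alpha}]\le C.\tag{6}$$

Suppose $\mathcal E_{x,\alpha}$ holds and the chain contains $x'\in X\setminus\{x\}$. Consider its path from $x$ to $x'$. If the path meets $K^+(x')$, let $z\in\partial K(x')$ be its first vertex there, and erase the rest of $K^+(x')$. Otherwise erase all of $K^+(x')$, and give $z=x'+e(x')$ the color of $\alpha$ not used by $x'$.

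In both cases the chain of $x$ is movable and contains $z$. Apply Lemma 10. The resulting map is boundedly many-to-one, so
$$\mu\bigl(\mathcal E_{x,\alpha},\ x'\in T_\alpha(x)\bigr)\le C\,\mathbb E\bigl[N_\alpha(T_\alpha(x)\cap K(x'));\ \mathcal E_{x,\alpha}\bigr].$$
Sum over $x'$ and use (6). □

We can now verify condition (b) of Lemma 5. Let $\Phi=\sum_{x\in X}\phi_x(\sigma_x)$. For each value of $\sigma_{>x}$, the map $F_x\mapsto\mathbb E[\sum_\alpha j_{x,\alpha}\mid\sigma_{\ge x}]$ is the Laplacian of a reversible Markov chain on the possible colors of $x$. This chain is irreducible by Lemma 11, so the range of the map consists of all functions with conditional mean zero. Working down from the largest point of $X$, we can thus choose the $F_x$ so that
$$\mathbb E\Bigl[\sum_{x'\ge x}\sum_\alpha j_{x',\alpha}\Bigm|\sigma_{\ge x}\Bigr]=\mathbb E[\Phi\mid\sigma_{\ge x}]-\mathbb E\Phi\quad\text{for every }x.$$
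At the smallest point this says $\mathbb E[\Psi\mid\sigma_X]=\Phi-\mathbb E\Phi$. Hence
$$\operatorname{Var}\Phi=\mathbb E[\Psi\Phi]\le\Bigl(\sum_{x,\alpha}\mathbb Ej_{x,\alpha}^2\Bigr)^{1/2}\Bigl(\sum_{\alpha,T}\mathbb E(\nabla_{\alpha,T}\Phi)^2\Bigr)^{1/2}.$$
By Lemma 12 the first sum is at most $C\operatorname{Var}\Phi$. For a movable chain,
$$(\nabla_{\alpha,T}\Phi)^2\le|T\cap X|\sum_{x\in T\cap X}\|\phi_x\|_\infty^2.$$
By Lemma 13 the second sum is therefore at most $C\sum\|\phi_x\|_\infty^2$. This proves (b), uniformly in $P$ and its colors.

*Conclusion.* By Lemma 5, the set $U=\Lambda\setminus P_t$ satisfies hypothesis (i) of Lemma 6 for every fixed $t$. We check (ii) for paths in $\Lambda'$.

Each $x\in W'$ is revealed an independent exponential time after its last predecessor. There are boundedly many ranks, so its revealing time depends only on the clocks within a bounded distance. It exceeds $t$ with probability at most $\theta(t)$, where $\theta(t)\to0$ uniformly in $x$ and $n$.

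A self-avoiding path with $\ell$ vertices contains at least $\lfloor\ell/L^d\rfloor$ points of $W$, and a fixed fraction of these have independent revealing times. So it lies in $U$ with probability at most $\theta(t)^{c\ell-1}$. A large fixed $t$ gives (ii).

Thus Lemma 6 applies to $A=[-n/2,n/2]^d$ with $r=\lfloor n/2\rfloor-L$. Restoring a deleted boundary edge conditions on an event at its endpoint in $\Lambda$. This event has probability bounded below, since by Lemma 9 it can be achieved by recoloring a cube of side $R$ containing that endpoint. Each restoration therefore changes the marginal on $A$ by at most $C|A|e^{-cn}$. There are $O(n^{d-1})$ boundary edges, and deleting all of them removes the dependence on $\tau$. □

**7. Proof of Theorem 3.** Write $\mathcal D$ for relative entropy. We use the block factorization theorem of Chen, Liu and Vigoda [8] in the following form. Suppose a law $\mu$ on $\{1,\dots,q\}^n$ satisfies (a) and (b) of Lemma 5 under every pinning, with $X$ the set of all unpinned coordinates. These conditions give marginal boundedness and spectral independence. Then for each $\theta\in(0,1)$ there is $\gamma>0$, depending only on $\theta,\varepsilon,C$, such that for large $n$ and all $\nu\ll\mu$,
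$$\mathbb E\,\mathcal D(\nu_{U^c}\|\mu_{U^c})\le(1-\gamma)\mathcal D(\nu\|\mu),\tag{7}$$
where $U$ is a uniform set of size $\lceil\theta n\rceil$. The left side decreases as $U$ grows. So (7) also holds, with another $\gamma$, when $U$ contains each coordinate independently with probability $1/(4\Delta)$.

Let $G$ have $n$ vertices and maximum degree at most $\Delta$. Let $\mu$ be uniform on the colorings of a spanning subgraph $G'$. The proof of Theorem 1 verified (a) and (b).

Let $\nu_0$ be the law of the greedy coloring of $G'$ in a uniformly random order. Obtain $\nu_{k+1}$ from $\nu_k$ by resampling the colors on a fresh copy of $U$ from the conditional law under $\mu$. By (7) and convexity,
$$\mathcal D(\nu_k\|\mu)\le(1-\gamma)^kn\log q.$$

For an edge $e$ of $G$, let $\nu(e)$ be the probability under $\nu$ that its endpoints have the same color. Given $U$ and $\sigma_{U^c}$, the law $\mu$ is a product over the components $S$ of $G[U]$. Each $S$ meets at most $\Delta|S|$ edges, each edge meets at most one $S$, and $\mathbb E\sum|S|^2\le Cn$. Apply Pinsker's inequality on each component, Cauchy–Schwarz, and superadditivity of relative entropy with respect to a product law. This gives
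$$\sum_e|\nu_{k+1}(e)-\nu_k(e)|\le C\sqrt{n\,\mathcal D(\nu_k\|\mu)}.$$
Summing from $k$ to infinity,
$$\frac1n\sum_e|\mu(e)-\nu_k(e)|\le C(1-\gamma)^{k/2}.\tag{8}$$

For fixed $k$, the number $\nu_k(e)$ is determined by the $r$-neighborhood of $e$ in the pair $(G,G')$, up to an error tending uniformly to zero as $r\to\infty$. For the resampling steps this follows from (3). For the greedy coloring, a path of $r$ successively earlier vertices leaves a given vertex with probability at most $\Delta^r/r!$.

Now let $G'=G^t$ retain each edge independently with probability $t$, and call its coloring law $\mu_t$. Adding an absent edge $e$ multiplies $Z$ by $1-\mu_t(e)\ge\frac12$, while $\mu_t(e)=0$ for a retained edge. Differentiating $\mathbb E\log Z(G^t)$ gives
$$\frac{\log Z(G)}n=\log q+\int_0^1\frac1{n(1-t)}\sum_e\mathbb E\log\bigl(1-\mu_t(e)\bigr)\,dt.$$
The integrand is bounded in absolute value by $\Delta$. By (8) and the locality of $\nu_k(e)$, it converges for each $t<1$ along any locally convergent sequence. Dominated convergence completes the proof. □

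**8. Remarks.** Theorem 2 cannot be strengthened to the bound of Theorem 1 for arbitrary regions. When $q=2d$, take a line segment in which each vertex sees the colors $3,\dots,q$, and no others, on its pinned neighbors. It must alternate between colors $1$ and $2$, and changing the boundary color at one end to $1$ determines all of it. This is why the order in Lemma 8 is needed.

We do not settle the uniqueness question of [17, 18] for all graphs. Theorem 1 covers growth rates below $e^c$, but our constant $c$ is far too small to offset growth like that of the tree. For graphs of faster growth, Theorem 3 shows that $\Delta+1$ colors make the free energy a local quantity. Whether they also give uniqueness remains open.
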